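\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Sums of four squares with missing digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem of finding integers with missing digits in a set about which we know only an exponential sum bound. We prove a fundamental lemma for sieving out digits: the number of forbidden digits can be a positive proportion of the base, and this proportion is linear in the exponent of the bound. There are two applications.
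\begin{itemize}
\item[1] In every large base, each large integer not divisible by $8$ is a sum of four squares of integers avoiding a given digit $a\neq 1$. A positive proportion of the digits can be avoided at once.
\item[2] Subject to a local condition, a monic polynomial of degree $k$ takes infinitely many values with a missing digit in every base $b\geq Ck^3$. Maynard's theorem requires $b>\exp\exp(2k)$.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}
This paper is about Diophantine problems in integers with missing digits. We begin with three concrete statements. They all come from one general result, Theorem \ref{Main}.

Throughout, $b\geq 2$ is the base and $E\subsetneq\{0,\dots,b-1\}$ is a set of forbidden digits. Let $\cA_E$ be the set of positive integers whose base $b$ expansions contain no digit from $E$, and put
\[
\alpha=\frac{\log(b-\#E)}{\log b}.
\]
For the sets $E$ considered below, $\cA_E$ has about $X^\alpha$ elements up to $X$. We write $r_4(N)$ for the number of $x\in\Z^4$ with $|x|^2=N$.

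\begin{thmx}\label{thm: A}
There is an absolute constant $b_0$ with the following property. Let $b\geq b_0$ and let $a\neq 1$ be a digit. Then every sufficiently large integer $N$ with $8\nmid N$ can be written as
\[
N=x_1^2+x_2^2+x_3^2+x_4^2,
\]
where $x_1,\dots,x_4$ are positive integers without the digit $a$ in base $b$.
\end{thmx}
\begin{rem*}
The digit $1$ is a true exception in every base. If $N=4b^{2n}-1$, then the largest $x_i$ lies in $[b^n,2b^n)$, so it begins with $1$. Three squares do not suffice, because of $N\equiv 7\bmod 8$.

If $8\mid N$, we can apply the theorem to $N-1^2$. Thus every large integer is a sum of at most five squares of integers without the digit $a$. If $b$ is not a power of $2$, five is the exact answer. Indeed, $(2^m)^2+(2^m)^2$ is the only way to write $2\cdot 4^m$ with at most four positive squares, and $a$ occurs among the leading digits of $2^m$ for infinitely many $m$. The best previous bound that we know of is $b^{640}$ squares, from a theorem of Green \cite{Green} which applies to much smaller digit sets.
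\end{rem*}

\begin{thmx}\label{thm: B}
There is an absolute constant $c>0$ with the following property. Suppose that $b\geq 1/c$, that $1\notin E$, and that
\[
\#(E\cap[1,y])\leq 1+cy\quad\text{for all } y\geq 1.
\]
Then for every sufficiently large $N$ with $8\nmid N$,
\[
\#\{x\in\cA_E^4: x_1^2+x_2^2+x_3^2+x_4^2=N\}\gg r_4(N)N^{2\alpha-2},
\]
with an absolute implied constant.
\end{thmx}
\begin{rem*}
The right-hand side is the order of magnitude predicted by the density of $\cA_E$. No additive structure is required of $E$. Some condition on the initial segments of $E$ is needed: if $E$ contains all the integers in $[y,2y)$ for an integer $y\geq1$, then no number $4y^2b^{2n}-1$ is represented.
\end{rem*}

\begin{thmx}\label{thm: C}
There is an absolute constant $c>0$ with the following property. Let $f\in\Z[x]$ be monic of degree $k\geq 2$ and let $E\neq\emptyset$. Suppose that for some integer $x_0$,
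\[
(f(x_0)\bmod b)\notin E\quad\text{and}\quad \gcd(f'(x_0),b)\cdot\#E\leq \frac{cb}{k^3}.
\]
Then for all sufficiently large $P$,
\[
\#\{1\leq x\leq P: f(x)\in\cA_E\}\gg_{b,f}P^{1-k(1-\alpha)}.
\]
\end{thmx}
\begin{rem*}
Take $f(x)=x^k$, $x_0=1$ and $E=\{0\}$. We see that there are infinitely many $k$th powers with no zero digit in every base $b\geq k^4/c$, and in every base $b\geq k^3/c$ coprime to $k$.

Maynard \cite{May15} obtained an asymptotic formula for one missing digit when $b>\exp\exp(2k)$. His method also allows $b^{1/(k2^k)-\epsilon}$ arbitrary missing digits in large bases. We obtain only a lower bound, but in a much wider range. For one missing digit the exponent $1-k(1-\alpha)$ is positive only when $b\log b\gg k$, so a power of $k$ is the natural size for the base.
\end{rem*}

The constants $b_0$ and $c$ are effective, but our $b_0$ is far larger than $10$. We now describe the two problems behind these theorems.

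\subsection{Waring's problem with missing digits}
Green \cite{Green} proved that if two coprime digits are allowed, then every large integer is a sum of at most $b^{160k^2}$ $k$th powers of integers using only those digits. When only a few digits are missing, one expects the number of summands to be close to the classical one.
\begin{ques}\label{ques1}
Does Lagrange's four square theorem hold in integers with a missing digit?
\end{ques}
Theorem \ref{thm: A} answers this for all large bases. The difficulty is that four variables are too few for the usual form of the circle method. One needs Kloosterman's refinement, which relies on Poisson summation and so does not apply directly to variables in a sparse set.

\subsection{Sieving out digits}
Let $\nu$ be a probability measure on the integers in $[0,b^n)$ whose exponential sums have a power saving with exponent $\sigma$. The standard way to show that $\nu(\cA_E)>0$ is to compare this saving with the $l^1$ norm of the Fourier transform of $\cA_E$. The general bound for the normalized $l^1$ norm has the form
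\[
\left(C\log b+C\sqrt{\#E}\right)^n
\]
when $\#E\leq b/2$, see \cite{May15} and \cite[Proposition 7.9]{HRY}. For small $\sigma$, this is useful only if $b$ is exponentially large in $1/\sigma$ and $\#E$ is at most a small power of $b$.
\begin{ques}\label{ques2}
Given only the exponent $\sigma$, how large must the base be, and how many digits can be forbidden?
\end{ques}
We show that $b\gg 1/\sigma$ and $\#E\ll\sigma b$ are enough, apart from a condition on boundedly many leading and trailing digits. The idea is to regard a forbidden digit in a given place as an event to be sieved out. A typical integer has few such events. So inclusion--exclusion can be stopped early, and the truncated sum has a far smaller $l^1$ norm than the indicator function of $\cA_E$.

\section{Results in this paper}
\subsection{Heights and uniform measures}
Write $[M]=\{0,\dots,M-1\}$ and $e(t)=e^{2\pi it}$. Let $\|t\|$ be the distance from $t\in\R$ to $\Z$. Fix the number $n$ of digits, and put $\T_n=\{h/b^n:h\in[b^n]\}$. The \emph{heights} of $t\in\R$ and of $\theta\in\R^s$ are
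\[
H(t)=\min_{q\geq 1}\max\{q,\ b^n\|qt\|\},\qquad H(\theta)=\max_{1\leq i\leq s} H(\theta_i),
\]
where $q$ runs over integers. Dirichlet's theorem gives $1\leq H\leq b^{n/2}$. For a measure $\nu$ we put $\hat\nu(\theta)=\int e(\theta\cdot x)\,d\nu(x)$.
\begin{defn}
A probability measure $\nu$ on $[b^n]^s$ is \emph{$(\sigma,A)$-uniform} if
\[
|\hat\nu(\theta)|\leq b^AH(\theta)^{-\sigma}\quad\text{for all }\theta\in\T_n^s.
\]
\end{defn}

\subsection{Inner and outer places}
Let $d_j(x)=\lfloor x/b^j\rfloor\bmod b$. A \emph{place} is a pair $(i,j)$ with $1\leq i\leq s$ and $0\leq j<n$. The digit of $x\in[b^n]^s$ in this place is $d_j(x_i)$. Given an integer $K\leq n/2$, we call the place \emph{inner} if $K\leq j<n-K$ and \emph{outer} otherwise. There are $2sK$ outer places.

\subsection{Results}
\begin{thm}[Fundamental lemma for digits]\label{Main}
Let $s\geq 1$ be an integer, $0<\sigma\leq 1$ and $A\geq 0$. Put
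\[
\gamma=\frac{\sigma}{300s^2},\qquad K=\left\lceil\frac{A+10+\log s}{\gamma}\right\rceil .
\]
Let $b\geq 4/\gamma$ and $n\geq 2K$, and let $\nu$ be a $(\sigma,A)$-uniform measure on $[b^n]^s$. For each place let $E_{ij}\subset[b]$, and suppose that $\#E_{ij}\leq\gamma b/4$ at the inner places. Define
\[
\Pi=\prod_{(i,j)\text{ inner}}\left(1-\frac{\#E_{ij}}{b}\right),\qquad
\Lambda=\sum_{(i,j)\text{ outer}}\nu\{x:d_j(x_i)\in E_{ij}\}.
\]
Then the set $\cA=\{x: d_j(x_i)\notin E_{ij}\text{ for all }(i,j)\}$ satisfies
\[
(0.99-\Lambda)\Pi\leq\nu(\cA)\leq 1.01\,\Pi.
\]
\end{thm}
The number $K$ depends on neither $b$ nor $n$. Thus, beyond the upper bound for $\hat\nu$, we need only look at boundedly many digits, one at a time. In particular there is no singular series over missing digits integers to evaluate.

\begin{rem}[Sharpness]
Let $s=1$. The condition $b\geq 1200/\sigma$ cannot be weakened to $b\log b\geq 1/\sigma$, whatever fixed $K$ we choose. Forbid one digit in each inner place and none in the outer places. Let $\nu$ be the normalized counting measure on the complement of $\cA$. For $t\in\T_n\setminus\{0\}$ and large $n$,
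\[
|\hat\nu(t)|\leq\frac{\Pi}{1-\Pi}\leq e^{-n/(2b)}\leq H(t)^{-1/(b\log b)}.
\]
However, $\Lambda=0$ and $\nu(\cA)=0$.
\end{rem}

\section{Other related works}
Waring's problem with conditions on the sum of digits was studied in \cite{TT}. Biggs and Brandes \cite{BB} developed a circle method for thin sets which covers missing digits integers. Lagrange's equation has been solved in almost primes \cite{BF}, and the recent preprint \cite{Primes} treats prime variables. These sets are only logarithmically sparse. Much thinner sets of squares which are bases of order four can be constructed at random \cite{Wirsing}. For missing digits in the represented number rather than in the variables, see \cite{Sabuncu}. For primes with missing digits, see \cite{May15}, \cite{May19}.

Our proof uses several known ideas. Estimates for the $l^1$ norms of missing digits sets go back at least to Dartyge and Mauduit \cite{DM}, and Lemma \ref{lem: hybrid} is a form of Maynard's hybrid estimate \cite{May15}. Yu \cite{Yu} pairs $l^1$ bounds with the Fourier decay of measures on real manifolds, and leaves finitely many leading digits free in order to suppress the low frequencies. Our outer places serve the same purpose at both ends of the expansion. The sieve inequality is that of the Brun--Hooley sieve \cite{Hooley}, \cite{FH}, with places instead of primes. Truncated inclusion--exclusion is also used in computer science to show that distributions with limited independence or small Fourier coefficients fool product tests \cite{EGLNV}, \cite{DETT}.

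\section{Preliminaries}
We use the notations $\ll$, $\gg$, $O(\cdot)$ in the usual way. Implied constants are absolute, except that they may depend on $\epsilon>0$ and on any subscripts.

\subsection{A norm for functions of digits}
A function $G:[b^m]\to\R$ is said to have \emph{length} $m$. We put
\[
\hat G(t)=b^{-m}\sum_{x\in[b^m]}G(x)e(-tx),\qquad
\|G\|_*=\sum_{h\in[b^m]}\ \sup_{h\leq b^mt\leq h+1}|\hat G(t)|,
\]
and $\E G=\hat G(0)$. If $G\geq 0$, then $|\hat G|\leq\E G$. The \emph{concatenation} of functions $G_1,G_2$ of lengths $m_1,m_2$ is defined by
\[
(G_1\otimes G_2)(x+b^{m_1}y)=G_1(x)G_2(y),\qquad x\in[b^{m_1}],\ y\in[b^{m_2}].
\]
Its Fourier transform is $\hat G_1(t)\hat G_2(b^{m_1}t)$. The constant function $\one$ of length $m$ satisfies
\begin{equation}\label{eqn: Dirichlet}
|\hat\one(t)|\leq\min\left\{1,\frac{1}{2b^m\|t\|}\right\}.
\end{equation}

\begin{lem}\label{lem: norm}
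(1) We have $\|G_1\otimes G_2\|_*\leq\|G_1\|_*\|G_2\|_*$.

(2) Let $0<\gamma\leq 1$ and $b\geq 4/\gamma$. Let $G$, of length $m$, be the indicator function of the event that $l$ specified digits lie in specified sets. Then $\|G\|_*\leq b^{2l+1+\gamma m}$.
\end{lem}
\begin{proof}
Write $h=h_1b^{m_2}+h_2$ with $h_1\in[b^{m_1}]$ and $h_2\in[b^{m_2}]$. If $h\leq b^{m_1+m_2}t\leq h+1$, then $h_1\leq b^{m_1}t\leq h_1+1$ and $h_2\leq b^{m_2}(b^{m_1}t-h_1)\leq h_2+1$. Summing over $h_1,h_2$ gives (1).

In (2), $G$ is a concatenation of $l$ indicator functions of length one and at most $l+1$ constant functions. Each of the former has norm at most $b$. By \eqref{eqn: Dirichlet}, the constant function of length $g$ has norm at most
\[
2+\sum_{1\leq h\leq b^g}\frac1h\leq 3+g\log b\leq\frac{3}{\gamma}b^{\gamma g}\leq b^{1+\gamma g}.
\]
Now apply (1).
\end{proof}

\subsection{Frequencies of bounded height}
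For $Q\geq 1$ we have
\begin{equation}\label{eqn: count}
\#\{t\in\T_n:H(t)\leq Q\}\leq\sum_{q\leq Q}q\left(\frac{2Q}{q}+1\right)\leq 3Q^2.
\end{equation}
The next lemma shows that a sum over these frequencies is controlled by the two ends of the expansion.

\begin{lem}\label{lem: hybrid}
Let $G=G_1\otimes G_2\otimes G_3$, where the factors have lengths $m$, $n-2m$, $m$, and suppose that $Q=b^{m/3}>2$. Then
\[
\sum_{t\in\T_n,\ H(t)\leq Q}|\hat G(t)|\leq\|G_1\|_*\,\|G_3\|_*\sup|\hat G_2|.
\]
\end{lem}
\begin{proof}
For $t=h/b^n$ we have $\hat G(t)=\hat G_1(t)\hat G_2(b^mt)\hat G_3(h/b^m)$. It is therefore enough to show that the map
\[
t\mapsto(\lfloor b^mt\rfloor,\ h\bmod b^m)
\]
is injective on the range of summation. Suppose that $t=h/b^n$ and $t'=h'/b^n$ have the same image. They lie within $Qb^{-n}$ of fractions $a/q$, $a'/q'$ with $q,q'\leq Q$. Since $2Qb^{-n}<b^{m-n}\leq b^{-m}$, we have
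\[
|a/q-a'/q'|<2b^{-m}<Q^{-2}.
\]
So the two fractions are equal. Then $|h-h'|\leq 2Q<b^m$, and hence $h=h'$.
\end{proof}

At very small heights, the inner digits can be replaced by their average.

\begin{lem}\label{lem: low}
Let $b\geq 13$, $K\geq 9$ and $n\geq 2K$. Let $T_1,T_3$ be indicator functions of length $K$, each depending on at most one digit. Let $G\geq 0$ have length $n-2K$. Put $F=T_1\otimes G\otimes T_3$ and $T=T_1\otimes\one\otimes T_3$. If $H(t)\leq Q\leq b^{K/3}$, then
\[
|\hat F(t)-\hat T(t)\,\E G|\leq Qb^{-K/3}\,\E G.
\]
\end{lem}
\begin{proof}
The left-hand side is at most
\begin{equation}\label{eqn: two factors}
|\hat T_1(t)|\cdot|\hat G(b^Kt)-\hat\one(b^Kt)\,\E G|.
\end{equation}
Write $t=a/q+\beta$ with $q\leq Q$ and $|\beta|\leq Qb^{-n}$. There is an interval $[u,u+L)\subset[0,K)$ of digits on which $T_1$ does not depend, with $L\geq(K-1)/2\geq K/3+1$.

Suppose first that $q\mid b^ua$. Then $|e(-b^Kty)-1|\leq 2\pi Qb^{-K}$ for all $y\in[b^{n-2K}]$. So the second factor in \eqref{eqn: two factors} is at most $4\pi Qb^{-K}\E G$, which is enough.

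Otherwise $\|b^ut\|\geq 1/Q-Qb^{-K}\geq 1/(2Q)$. By \eqref{eqn: Dirichlet}, the first factor in \eqref{eqn: two factors} is at most $Qb^{-L}$. The second is at most $2\E G$, and the lemma follows.
\end{proof}

\subsection{Exponential sums over lattice points on spheres}\label{sec: Magyar}
Let $\omega$ be the rotation invariant probability measure on the unit sphere of $\R^4$. Recall that $\hat\omega(\xi)\ll(1+|\xi|)^{-3/2}$. Let $N\geq 1$ be an integer and $X=\sqrt N$. For $q\geq1$ and $l\in\Z^4$ define
\[
S(q,l)=q^{-4}\sum_{\substack{a\bmod q\\ (a,q)=1}}\ \sum_{y\in(\Z/q\Z)^4}e\left(\frac{a(|y|^2-N)+l\cdot y}{q}\right).
\]
We use Magyar's form of the Kloosterman refinement \cite[Lemma 1 and (1.13)]{Magyar}, see also \cite[Section 2]{Hughes}. There is a fixed smooth function $\Psi$, supported in $[-1/4,1/4]^4$ and equal to $1$ on $[-1/8,1/8]^4$, such that uniformly in $\theta\in\R^4$,
\begin{multline}\label{eqn: Magyar}
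\sum_{x\in\Z^4,\ |x|^2=N}e(\theta\cdot x)\\
=\pi^2N\sum_{q\leq X}\sum_{l\in\Z^4}S(q,l)\Psi(q\theta-l)\,\hat\omega\left(X(\theta-l/q)\right)+O(N^{3/4+\epsilon}).
\end{multline}
Moreover, if $q=2^vq'$ with $q'$ odd and $\rho(q)=2^v\gcd(q',N)$, then
\begin{equation}\label{eqn: Weil}
S(q,l)\ll q^{-3/2+\epsilon}\rho(q)^{1/2}.
\end{equation}

\subsection{Exponential sums over polynomials}
Let $k\geq 2$, and let $F\in\Z[y]$ have degree $k$. Suppose that $q$ and the non-constant coefficients of $F$ have no common factor. Hua's estimate, with the dependence on $k$ proved by Stechkin \cite{Stechkin}, says that for an absolute constant $C$,
\begin{equation}\label{eqn: Hua}
\left|\frac1q\sum_{y\bmod q}e(F(y)/q)\right|\leq e^{Ck}q^{-1/k}.
\end{equation}
Next let $F\in\R[y]$ have degree $k$ and leading coefficient $\vartheta$, where $|\vartheta-a/q|\leq q^{-2}$ and $(a,q)=1$. Vinogradov's mean value theorem \cite{BDG}, combined with \cite[Theorem 5.2]{Vaughan}, gives
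\begin{equation}\label{eqn: Weyl}
\sum_{1\leq y\leq Y}e(F(y))\ll_k Y^{1+\epsilon}\left(\frac1q+\frac1Y+\frac q{Y^k}\right)^{1/(k(k-1))}.
\end{equation}
For $k=2$ this is Weyl's inequality.

\section{Proof of Theorem \ref{Main}}
We keep the notation of the theorem and put $\lambda=\gamma K$. Thus
\[
\lambda\geq A+10+\log s,\qquad b\geq 1200s^2.
\]
The symbol $\E$ denotes the average over $[b^n]^s$, under which the digits are independent. We write $\nu(F)=\int F\,d\nu$.

\subsection{The sieve weights}
Put $m_r=2^rK$ for $r\geq 0$. For each coordinate $i$ and each $r$, consider the two sets of places
\begin{align*}
&\{(i,j):m_r\leq j<m_{r+1},\ j<n/2\},\\
&\{(i,j):n-m_{r+1}\leq j<n-m_r,\ j\geq n/2\}.
\end{align*}
The non-empty sets of this form are the \emph{blocks of generation $r$}. The blocks partition the inner places. For a block $B$ of generation $r$ we write $m_B=m_r$. Then $\#B\leq m_B<n/2$.

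Fix a block $B$. Write $m=m_B$ and $\ell=2\lceil\gamma m\rceil$. Let $h(x)$ be the number of $(i,j)\in B$ with $d_j(x_i)\in E_{ij}$. Let $I_B$ be the indicator function of $\{h=0\}$, and put
\[
U_B=\sum_{l=0}^{\ell}(-1)^l\binom hl,\qquad V_B=\binom h{\ell+1}.
\]
Since $\ell$ is even, $U_B=\binom{h-1}{\ell}$ when $h\geq 1$. Hence
\begin{equation}\label{eqn: Bonferroni}
0\leq I_B\leq U_B\leq I_B+V_B.
\end{equation}
We have $\E I_B\geq(1-\gamma/4)^m\geq e^{-\gamma m/2}$, and
\begin{equation}\label{eqn: tail}
\E V_B\leq\frac{(\gamma m/4)^{\ell+1}}{(\ell+1)!}\leq\left(\frac e8\right)^{2\gamma m}\leq e^{-2\gamma m}\leq e^{-\gamma m}\,\E I_B.
\end{equation}
We assign weights to the three functions $\one,U_B,V_B$ by
\[
w(\one)=1,\qquad w(U_B)=\E U_B,\qquad w(V_B)=e^{-\gamma m}\,\E U_B.
\]
Let $G_B$ be any one of them, regarded as a function of length $\#B$. We claim that
\begin{equation}\label{eqn: block}
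|\hat G_B|\leq\E G_B\leq w(G_B),\qquad\|G_B\|_*\leq b^{10\gamma m}w(G_B).
\end{equation}
The first assertion follows from \eqref{eqn: Bonferroni} and \eqref{eqn: tail}. For the second, note that $\binom hl$ is the sum, over all sets of $l$ places in $B$, of the indicator function of the event that all these places carry forbidden digits. So $G_B$ is a signed sum of at most
\[
\sum_{l\leq\ell+1}\binom ml\leq\gamma^{-\ell-1}(1+\gamma)^m\leq b^{\ell+1+\gamma m}
\]
indicator functions. By Lemma \ref{lem: norm}, each has norm at most $b^{2\ell+3+\gamma m}$. Since $\ell\leq 2\gamma m+2$ and $\gamma m\geq 10$, we obtain
\[
\|G_B\|_*\leq b^{8\gamma m+10}\leq b^{9\gamma m}.
\]
Finally $w(G_B)\geq e^{-3\gamma m/2}\geq b^{-\gamma m}$. This proves \eqref{eqn: block}.

\subsection{Integrating the sieve weights}
\begin{prop}\label{prop: integrate}
For each block $B$ choose $G_B\in\{\one,U_B,V_B\}$. Put $G=\prod_BG_B$ and $w(G)=\prod_Bw(G_B)$. Let $T$ be either $\one$ or the indicator function of a condition on the digit in one outer place. Then
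\[
|\nu(TG)-\nu(T)\,\E G|\leq b^{-3\lambda}w(G).
\]
\end{prop}
\begin{proof}
The function $F=TG$ has the form $\prod_iF_i(x_i)$. Put $\hat F(\theta)=\prod_i\hat F_i(\theta_i)$, and define $\hat T$ in the same way. Fourier inversion gives
\begin{equation}\label{eqn: inversion}
\nu(F)-\nu(T)\,\E G=\sum_{\theta\in\T_n^s}\left(\hat F(\theta)-\hat T(\theta)\,\E G\right)\hat\nu(\theta).
\end{equation}

We first show that for every $r\geq 0$,
\begin{equation}\label{eqn: l1}
\sum_{\theta\in\T_n^s,\ H(\theta)\leq b^{m_r/3}}|\hat F(\theta)|\leq b^{20s\gamma m_r}w(G).
\end{equation}
Both sides are products over the coordinates, so we fix $i$. The function $F_i$ is the concatenation of two outer factors of length $K$ and the functions $G_B$ belonging to this coordinate. By Lemma \ref{lem: norm}, each outer factor has norm at most $b^{3+\gamma K}\leq b^{10\gamma K}$. Note also that $K+m_0+\dots+m_{r-1}=m_r$.

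If $2m_r\leq n$, apply Lemma \ref{lem: hybrid} with $m=m_r$. Each end consists of one outer factor and one block of each generation less than $r$. By Lemma \ref{lem: norm} and \eqref{eqn: block}, its norm is at most $b^{10\gamma m_r}$ times the product of the weights of its blocks. The Fourier transform of the middle part is bounded by the product of the remaining weights. This gives the required bound. If $2m_r>n$, all the blocks have generation less than $r$. Then the same bound follows from $\sum_{t\in\T_n}|\hat F_i(t)|\leq\|F_i\|_*$. This proves \eqref{eqn: l1}.

Now put $Q=b^{K/(12s)}$. Suppose that $H(\theta)>Q$, and let $r\geq 0$ be minimal with $H(\theta)\leq b^{m_r/3}$. Then $H(\theta)>b^{m_r/(12s)}$. Since $\sigma=300s^2\gamma$, this gives $|\hat\nu(\theta)|\leq b^{A-25s\gamma m_r}$. By \eqref{eqn: l1},
\[
\sum_{H(\theta)>Q}|\hat F(\theta)\hat\nu(\theta)|\leq w(G)\sum_{r\geq 0}b^{A-5s\gamma m_r}\leq 2b^{-4\lambda}w(G).
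\]
The case where every $G_B$ is $\one$ gives the bound $2b^{-4\lambda}$ for the same sum with $T$ in place of $F$. As $\E G\leq w(G)$, the frequencies with $H(\theta)>Q$ contribute at most $4b^{-4\lambda}w(G)$ to \eqref{eqn: inversion}.

If $H(\theta)\leq Q$, we apply Lemma \ref{lem: low} to one coordinate at a time and obtain
\[
|\hat F(\theta)-\hat T(\theta)\,\E G|\leq sQb^{-K/3}\,\E G.
\]
By \eqref{eqn: count}, these frequencies contribute at most
\[
s3^sQ^{2s+1}b^{-K/3}\,\E G\leq b^{s-K/12}\,\E G\leq b^{-4\lambda}w(G),
\]
because $K/12\geq 25s^2\lambda$. The proposition follows since $5b^{-4\lambda}\leq b^{-3\lambda}$.
\end{proof}

\subsection{The upper and lower estimates}
Put $I=\prod_BI_B$, $U=\prod_BU_B$ and $W=\E U=w(U)$. Also put $\delta=b^{-3\lambda}$ and
\[
\Delta=\sum_Be^{-\gamma m_B}\leq 2s\sum_{r\geq 0}e^{-2^r\lambda}\leq 3se^{-\lambda}<10^{-3}.
\]
Since $2s\leq b$ and $K\leq\lambda b$, we have $(2sK+1)\delta<10^{-3}$. By \eqref{eqn: Bonferroni} and \eqref{eqn: tail},
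\[
\Pi=\E I\leq W\leq e^\Delta\Pi.
\]
Since $1_\cA\leq U$, Proposition \ref{prop: integrate} gives $\nu(\cA)\leq(1+\delta)W\leq 1.01\,\Pi$.

For the lower estimate, replace the factors $U_B$ of $U$ by $I_B$ one at a time. By \eqref{eqn: Bonferroni},
\[
U-I\leq\sum_BV_B\prod_{B'\neq B}U_{B'}.
\]
Let $T_{ij}$ be the indicator function of $\{d_j(x_i)\in E_{ij}\}$. Then
\[
1_\cA\geq I-\sum_{(i,j)\text{ outer}}T_{ij}I\geq U-\sum_BV_B\prod_{B'\neq B}U_{B'}-\sum_{(i,j)\text{ outer}}T_{ij}U.
\]
Proposition \ref{prop: integrate} applies to each term on the right. The term indexed by $B$ has weight $e^{-\gamma m_B}W$. Therefore
\[
\nu(\cA)\geq\left(1-\delta-(1+\delta)\Delta-\Lambda-2sK\delta\right)W\geq(0.99-\Lambda)W.
\]
If $\Lambda\leq 0.99$, this is at least $(0.99-\Lambda)\Pi$. Otherwise there is nothing to prove. Theorem \ref{Main} follows. \qed

\section{Fourier decay for lattice points on spheres}
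Let $\mu_N$ be the normalized counting measure on $\{x\in\Z^4:|x|^2=N\}$, and let $X=\sqrt N$. For $\theta\in\R^4$ write $\|\theta\|=\max_i\|\theta_i\|$, and put
\[
H_X(\theta)=\min_{q\geq 1}\max\{q,\ X\|q\theta\|\}.
\]
We need a bound for $\hat\mu_N$ with no factor $N^\epsilon$, even when $N$ has many small prime factors.

\begin{lem}\label{lem: sphere}
Let $N$ run over the positive integers not divisible by $8$.

(1) We have $\hat\mu_N(\theta)\ll H_X(\theta)^{-1/3}$ for all $\theta\in\R^4$.

(2) As $N\to\infty$, the distribution of $x/X$ under $\mu_N$ converges weakly to $\omega$.

(3) Let $R\subset\Z/M\Z$ and $1\leq i\leq 4$. If $N$ is large in terms of $M$, then
\[
\mu_N\{x:(x_i\bmod M)\in R\}\ll(\#R/M)^{1/2}.
\]
\end{lem}
\begin{proof}
We may assume that $N$ is large. Let $N'\geq N/4$ be the odd part of $N$. Jacobi's formula gives
\begin{equation}\label{eqn: Jacobi}
r_4(N)\geq 8\sum_{d\mid N'}d\geq 2N\sum_{d\mid N'}\frac1d.
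\end{equation}

\emph{Large heights.} Put $h_q=\max\{q,X\|q\theta\|\}$. For each $q$, at most one $l$ contributes to \eqref{eqn: Magyar}. By \eqref{eqn: Weil} and \eqref{eqn: Jacobi}, its contribution to $\hat\mu_N(\theta)$ is
\[
\ll q^{-3/2+\epsilon}\rho(q)^{1/2}\left(1+\frac{X\|q\theta\|}{q}\right)^{-1/2}\leq q^{-1+\epsilon}\rho(q)^{1/2}h_q^{-1/2}.
\]
Also
\[
\sum_{q\leq X}\frac{\rho(q)^{1/2}}{q}\leq\sum_{v\geq 0}2^{-v/2}\sum_{d\mid N}d^{-1/2}(1+\log X)\ll X^\epsilon.
\]
So for any $Y\geq 1$, the terms with $h_q\geq Y$ contribute $O(X^\epsilon Y^{-1/2})$ in total. The error term in \eqref{eqn: Magyar} contributes $O(X^{-1/2+\epsilon})$. Since $H_X(\theta)\leq X$, this proves (1) when $H_X(\theta)\geq X^{1/10}$.

\emph{Small heights.} Any other $\theta$ can be written as $\theta_0+\beta$, where $\theta_0$ is a rational vector with least common denominator $q_0\leq X^{1/10}$ and $\max_i|\beta_i|\leq X^{-9/10}$. Consider any $\theta$ of this form, and let $q\leq X^{1/2}$. If $q_0\nmid q$, then $\|q\theta\|\geq 1/q_0-X^{-2/5}$, so $h_q\geq X^{1/2}$. If $q_0\mid q$, the only contributing vector is $l=q\theta_0$, and $\Psi(q\theta-l)=1$. Taking $Y=X^{1/2}$ above, we find that
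\begin{equation}\label{eqn: major}
\hat\mu_N(\theta_0+\beta)=\mathfrak s(\theta_0)\,\hat\omega(X\beta)+O(X^{-1/5}),
\end{equation}
where
\[
\mathfrak s(\theta_0)=\frac{\pi^2N}{r_4(N)}\sum_{q\leq X^{1/2},\ q_0\mid q}S(q,q\theta_0).
\]

We bound the last sum by an Euler product. By the Chinese remainder theorem, $S(q,l)$ is the product of the sums $S(p^u,l_p)$ over $p^u\,\|\,q$, where $l_p$ is $l$ times an integer coprime to $p$. For odd $p$, evaluating the Gauss sums gives
\[
S(p^u,l)=p^{-2u}\sum_{a\bmod p^u,\ p\nmid a}e\left(\frac{-aN-\overline{4a}\,|l|^2}{p^u}\right).
\]
Hence $|S(p^u,l)|\leq\varphi(p^u)p^{-2u}$. For $p=2$ the same bound holds with an extra factor $4$. Let $p^v\,\|\,q_0$. The Euler factor at $p$ is a sum over $u\geq v$, and we bound it as follows.
\begin{itemize}
\item If $p=2$, it is $O(2^{-v})$.
\item If $p$ is odd and $v\geq 1$, it is at most $\sum_{u\geq v}\varphi(p^u)p^{-2u}=p^{-v}$.
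\item If $p$ is odd and $v=0$, then $p^u\mid l$ and the sum over $a$ is a Ramanujan sum. So the factor is at most
\[
\sum_{u\geq 0}p^{-2u}\gcd(p^u,N)\leq(1-p^{-2})^{-1}\sum_{p^u\mid N}p^{-u}.
\]
\end{itemize}
Together with \eqref{eqn: Jacobi}, these give $\mathfrak s(\theta_0)\ll 1/q_0$. Since $H_X(\theta)\leq q_0(1+X|\beta|)$, the remaining case of (1) follows from \eqref{eqn: major}.

Taking $\theta_0=\beta=0$ in \eqref{eqn: major} shows that $\mathfrak s(0)\to 1$. Thus $\hat\mu_N(\xi/X)\to\hat\omega(\xi)$ for each $\xi\in\R^4$, which proves (2).

For (3), suppose that $\theta_0$ is a multiple of the coordinate vector $\mathbf e_i$. Let $p$ be odd with $v=1$. In the term $u=1$ we have $p\nmid|l|^2$, so Weil's bound for Kloosterman sums gives $|S(p,l)|\leq 2p^{-3/2}$. The Euler factor is then at most $3p^{-3/2}$. Hence $\mathfrak s(\theta_0)\ll\kappa(q_0)$, where $\kappa$ is the multiplicative function with $\kappa(p)=3p^{-3/2}$ and $\kappa(p^v)=p^{-v}$ for $v\geq 2$. The series $\sum_q\varphi(q)\kappa(q)^2$ converges, since its Euler factors are $1+O(p^{-2})$. By Parseval's identity and \eqref{eqn: major}, for large $N$,
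\begin{align*}
M\sum_{z\bmod M}\mu_N\{x_i\equiv z\bmod M\}^2&=\sum_{a\bmod M}|\hat\mu_N(a\mathbf e_i/M)|^2\\
&\ll\sum_{q_0\mid M}\varphi(q_0)\kappa(q_0)^2+MX^{-2/5}\ll 1.
\end{align*}
Now (3) follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proofs of Theorems \ref{thm: A}, \ref{thm: B}, \ref{thm: C}}
\subsection{Theorems \ref{thm: A} and \ref{thm: B}}
Theorem \ref{thm: A} is the case $E=\{a\}$ of Theorem \ref{thm: B}, so we prove the latter. We take $c$ small, and $N$ large in terms of $b$. The hypotheses give $\#E\leq 2+cb\leq 3cb$. Let $X=\sqrt N$, and define $n$ by $b^{n-1}\leq X<b^n$.

\emph{Choice of the measure.} Fix smooth functions $\phi_1,\phi_2:\R^4\to[0,1]$, supported in the boxes
\[
[0.45,0.55]^4\quad\text{and}\quad[0.9,1]\times[0.15,0.25]^3
\]
respectively, whose integrals against $\omega$ are positive. This is possible because the unit vectors $(1,1,1,1)/2$ and $(5,1,1,1)/\sqrt{28}$ are interior points of the two boxes.

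Let $a\geq 2$ be the least non-zero element of $E$, and consider the intervals
\[
J_j=[ab^j/X,\ (a+1)b^j/X],\qquad j\geq 0.
\]
Since $b>10$, at most one of them meets $[0.15,1]$. The ratio of its endpoints is at most $3/2$, so it cannot meet both $[0.45,0.55]$ and $[0.15,0.25]\cup[0.9,1]$. We can therefore choose $\phi\in\{\phi_1,\phi_2\}$ such that no point of its support has a coordinate in any $J_j$. If $E\subset\{0\}$, take $\phi=\phi_1$ and ignore the references to $a$ below.

Put $Z=\int\phi(x/X)\,d\mu_N(x)$ and $d\nu(x)=Z^{-1}\phi(x/X)\,d\mu_N(x)$. Lemma \ref{lem: sphere}(2) gives $Z\gg 1$, so $\nu$ is at most a constant multiple of $\mu_N$. On the support of $\nu$ we have $b^{n-2}\leq x_i<b^n$.

\emph{Uniformity.} Write $\phi(y)=\int\tilde\phi(\xi)e(\xi\cdot y)\,d\xi$, where $\tilde\phi$ is a Schwartz function. From the definitions,
\[
H(\theta)\leq bH_X(\theta)\leq b(1+|\xi|)H_X(\theta+\xi/X).
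\]
By Lemma \ref{lem: sphere}(1),
\[
\hat\nu(\theta)=\frac1Z\int\tilde\phi(\xi)\hat\mu_N(\theta+\xi/X)\,d\xi\ll b^{1/3}H(\theta)^{-1/3}.
\]
As $b\geq 1/c$, the measure $\nu$ is $(1/3,1)$-uniform. We apply Theorem \ref{Main} with $s=4$, so that $\gamma$ and $K$ are absolute constants. We take
\[
E_{ij}=E\ \text{ for } j\leq n-2,\qquad E_{i,n-1}=E\setminus\{0\}.
\]
The conditions on $b$ and $\#E_{ij}$ hold when $c$ is small. Every point of $\cA$ in the support of $\nu$ belongs to $\cA_E^4$.

\emph{The outer places.} If $j<K$, Lemma \ref{lem: sphere}(3) with $M=b^K$ gives
\[
\nu\{d_j(x_i)\in E\}\ll c^{1/2}.
\]
Now let $n-K\leq j<n$, and put $Y=X/b^j\in[1,b^K)$. Suppose that $x$ is in the support of $\nu$ and $d_j(x_i)\in E_{ij}$. Then $z=\lfloor x_i/b^j\rfloor$ satisfies
\[
1\leq z\leq Y,\qquad z\neq a,\qquad(z\bmod b)\in E.
\]
Here $z\neq 0$ because $x_i\geq b^{n-2}$ and $0\notin E_{i,n-1}$, while $z\neq a$ by the choice of $\phi$. If $Y<b$, the hypothesis on $E$ shows that there are at most $cY$ such integers $z$. If $Y\geq b$, there are at most $(Y/b+1)\#E\leq 6cY$. So $x_i/X$ lies in a union of at most $b^K$ intervals of total length at most $6c$.

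The marginals of $\omega$ have bounded densities. By Lemma \ref{lem: sphere}(2), the distribution function of $x_i/X$ under $\mu_N$ therefore converges uniformly to that of the marginal. It follows that $\nu\{d_j(x_i)\in E_{ij}\}\ll c$ for large $N$.

Altogether $\Lambda\ll c^{1/2}$, so $\Lambda\leq 1/2$ if $c$ is small enough. By Theorem \ref{Main}, the number of representations is at least
\[
Zr_4(N)\nu(\cA)\gg r_4(N)\left(1-\frac{\#E}b\right)^{4(n-1)}\geq r_4(N)N^{2\alpha-2}.
\]
This proves Theorem \ref{thm: B}. \qed

\subsection{Theorem \ref{thm: C}}
We may assume that $0\leq x_0<b$. Put $g=\gcd(f'(x_0),b)$ and $\eta=\#E/b$. Thus $g\eta\leq c/k^3$, and $b\geq k^3/c$ because $E\neq\emptyset$. Let $n$ be large in terms of $b$ and $f$, and put
\[
F(y)=f(x_0+by),\qquad Y=b^{n/k-1}.
\]
Choose $y$ uniformly from the integers in $[4^{-1/k}Y,2^{-1/k}Y]$, and let $\nu$ be the distribution of $F(y)$. We have
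\[
F(y)/b^n=(y/Y)^k+O_{b,f}(1/Y).
\]
So $F(y)$ has exactly $n$ digits. As $n\to\infty$, the distribution of $F(y)/b^n$ converges to the probability density $\psi$ on $[1/4,1/2]$ which is proportional to $z^{1/k-1}$. This density is monotone on that interval and at most $8$. Hence
\[
\int\psi(z)e(\xi z)\,dz\ll(1+|\xi|)^{-1}.
\]
We claim that $\nu$ is $(\sigma,1)$-uniform with $\sigma=1/(4k^3)$.

\emph{Small heights.} Suppose that $H(t)\leq Y^{1/4}$. Write $t=a/q+\beta$ with $(a,q)=1$ and $q,\ b^n|\beta|\leq Y^{1/4}$. Splitting $y$ into residue classes modulo $q$ and comparing each sum with an integral, we obtain
\[
\hat\nu(t)=\frac1q\sum_{y\bmod q}e\left(\frac{aF(y)}q\right)\cdot\int\psi(z)e(b^n\beta z)\,dz+O_{b,f}(Y^{-1/2}).
\]
The leading coefficient of $F$ is $b^k$. So the greatest common divisor of $q$ and the non-constant coefficients of $aF$ divides $b^k$. After cancelling it, \eqref{eqn: Hua} bounds the first factor by $e^{Ck}bq^{-1/k}$. This factor also has modulus at most $1$, so it is bounded by
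\[
\left(e^{Ck}bq^{-1/k}\right)^{1/k}\leq e^Cb^{1/2}q^{-1/k^2}.
\]
Since $H(t)\leq q(1+b^n|\beta|)$, we get $\hat\nu(t)\ll b^{1/2}H(t)^{-1/k^2}$ for large $n$, with an absolute constant. This proves the claim for such $t$ if $c$ is small.

\emph{Large heights.} Suppose that $H(t)>Y^{1/4}$. By Dirichlet's theorem there are coprime $a,q$ with $1\leq q\leq Y^{k-1/5}$ and $|qb^kt-a|\leq Y^{1/5-k}$. If $q\leq Y^{1/5}$, then $H(t)\leq b^kY^{1/5}$ because $b^n=b^kY^k$. This is impossible for large $n$. So $q>Y^{1/5}$, and \eqref{eqn: Weyl} applied to $tF$ gives $|\hat\nu(t)|\leq Y^{-1/(5k^2)}$ for large $n$. On the other hand, $H(t)\leq(bY)^{k/2}$, so
\[
H(t)^{-\sigma}\geq(bY)^{-1/(8k^2)}\geq Y^{-1/(5k^2)}.
\]
This proves the claim.

\emph{The outer places.} Apply Theorem \ref{Main} with $s=1$ and with $E$ forbidden in every place. Here $\gamma=1/(1200k^3)$ and $K=13200k^3$, and the conditions on $b$ and $\#E$ hold when $c$ is small.

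The last digit of $F(y)$ is never in $E$. Let $1\leq j<K$. For $x\equiv x_0\bmod b$ and any integer $z$,
\[
f(x+b^jz)\equiv f(x)+f'(x_0)b^jz\pmod{b^{j+1}}.
\]
Thus $d_j(f(x+b^jz))$ takes each value at most $g$ times as $z$ runs over $[b]$. As $n\to\infty$, the integer $x_0+by$ equidistributes among the classes modulo $b^K$ which are congruent to $x_0$ modulo $b$. So $\nu\{d_j\in E\}\leq g\eta+o(1)$.

Finally, let $1\leq j\leq K$. The condition $d_{n-j}(F(y))\in E$ says that $F(y)/b^n$ lies in a fixed finite union of intervals of total length $\eta$. It has probability at most $8\eta+o(1)$.

Therefore $\Lambda\leq 9Kg\eta+o(1)\leq 1/2$ if $c$ is small enough. By Theorem \ref{Main}, the number of $y\leq Y$ with $F(y)\in\cA_E$ is
\[
\gg_k Y(1-\eta)^n\gg_{b,k}Y^{1-k(1-\alpha)}.
\]
Taking the largest $n$ with $x_0+bY\leq P$ proves Theorem \ref{thm: C}. \qed

\section{Further discussions}
We end with three problems which our method leaves open.
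\begin{itemize}
\item First, we have not tried to make $b_0$ small, and we do not expect that optimizing the constants would reach the decimal system.
\begin{ques}
Is every large integer not divisible by $8$ a sum of four squares of integers without the decimal digit $7$?
\end{ques}
\item Second, Theorems \ref{thm: B} and \ref{thm: C} give lower bounds only. An asymptotic formula would involve real and $b$-adic densities, and these depend on the outer places, which we treated by a union bound.
\item Third, it is natural to ask for the analogue of Theorem \ref{thm: A} for three squares, under suitable local conditions. Theorem \ref{Main} needs only some positive exponent $\sigma$. The main missing ingredient is thus a power saving, uniform in the frequency, for exponential sums over the lattice points on a sphere in $\R^3$.
\end{itemize}

\end{document}
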